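# Pathwidth and cutwidth are as easy to approximate as vertex separators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce the approximation of pathwidth to the approximation of sparsest vertex cuts, losing only a constant factor. This gives polynomial-time $O(\sqrt{\log n})$-approximations for pathwidth and cutwidth, where the best previous ratio was $O(\log n)$. It also gives constant-factor approximations for both parameters on planar graphs and on every class excluding a fixed minor.

## 1. Introduction

Write $\mathrm{pw}$, $\mathrm{tw}$ and $\mathrm{cw}$ for the pathwidth, treewidth and cutwidth of a simple $n$-vertex graph.

### Previous results

Recursive balanced separation approximates pathwidth and cutwidth within $O(\log^2 n)$ [3, 14], and within $O(\log^{3/2}n)$ using the separators of Feige, Hajiaghayi and Lee [8]. Bansal, Katzelnick and Schwartz [2] obtained $\log^{1+o(1)}n$. The current record for both problems is $O(\log n)$, due to Anand [1]. It matches the integrality gap of the standard linear programs.

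In terms of treewidth, the best ratio for pathwidth is $O(\mathrm{tw}\sqrt{\log \mathrm{tw}})$, due to Groenland, Joret, Nadara and Walczak [9]. On planar graphs, and for algorithms running in time $2^{O(\mathrm{tw})}n^{O(1)}$, the best ratio I know of is $O(\min\{\log n,\mathrm{tw}\})$. Pathwidth can be computed exactly in time $n^{f(\mathrm{tw})}$ [4]. Bonnet [5] proved that constant-factor approximation of pathwidth or cutwidth is NP-hard on general graphs.

### New results

**Theorem 1.**

1. In randomized polynomial time, pathwidth can be approximated within $O(\sqrt{\log(\mathrm{tw}+2)})$ and cutwidth within $O(\sqrt{\log(\mathrm{cw}+2)})$. Both ratios are $O(\sqrt{\log n})$.
2. On graphs excluding a fixed minor, pathwidth and cutwidth can be approximated within a constant factor in randomized polynomial time.
3. Pathwidth can be approximated within an absolute constant factor in time $2^{O(\mathrm{tw})}n^{O(1)}$.

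Each algorithm outputs the decomposition or ordering. The first bound matches the best known ratio for treewidth [8].

All three statements follow from one reduction. A *separation* is a partition $(P,S,Q)$ of the vertices with no edge between $P$ and $Q$. Given vertex weights $\nu$ in $[0,1]$, its *balance* is $\min\{\nu(P\cup S),\nu(Q\cup S)\}$. For an integer $\alpha\ge40$, an **$\alpha$-oracle** does one of two things:

- it returns a separation of balance greater than $40|S|$; or
- it correctly reports that every separation has balance at most $\alpha|S|$. We then call $\nu$ *$\alpha$-linked*.

**Theorem 2.** Given an $\alpha$-oracle for the induced subgraphs of $G$, a deterministic polynomial-time algorithm finds a path decomposition of $G$ with bags of size at most $10^{32}\alpha(\mathrm{pw}(G)+1)$.

The exponent of the running time is a large absolute constant. No constants have been optimized.

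### The idea

The plan resembles the homotopic Fréchet distance algorithm of Har-Peled, Nayyeri, Salavatipour and Sidiropoulos [10]. They guess a budget for a sweeping curve and mark as *tall* the places it cannot afford to cross. They grow a set of tall places greedily until it is *saturated*, and compare with the optimal sweep to show that the resulting region has a short boundary. They sweep that region by divide and conquer, which costs them a factor $\log n$.

Here a region is tall when our own algorithm, called recursively with a slightly smaller budget, fails on it. An optimal path decomposition must devote almost a whole bag to such a region. Hence tall regions that are strongly connected to each other must lie in series. Greedy saturation finds their order, and a series of any length can be swept for a single additive charge. The charges at different scales form a geometric series, so no factor $\log n$ appears.

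That tall regions lie in series is a quantitative form of the three-branch obstruction to small pathwidth [7, 9]. We also borrow top-down splitting from [16], well-linked decompositions from [6, 15], and separations with one already solved side from [11].

## 2. Preliminaries

For $U\subseteq V(G)$, let $N(U)$ be the set of neighbors of $U$ outside $U$, and let $N[U]=U\cup N(U)$. Put $\omega(U)=\mathrm{pw}(G[U])+1$ and $\omega(\emptyset)=0$.

A set $U$ is *solved within $W$* if we have computed a path decomposition of $G[U]$ with bags of size at most $W$. The empty set is solved within every $W$, and subsets of solved sets are solved. If every component of $G[U\setminus X]$ is solved within $W\ge0$, then $U$ is solved within $W+|X|$.

All weights lie in $[0,1]$ and are multiples of $1/n_0$, where $n_0$ is the order of the original input graph. Every set function we minimize is a nonnegative combination of coverage functions, such as $|N[U]|$, plus a modular function. It is therefore submodular and can be minimized in polynomial time.

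Let $\mu$ be a weighting of $G=(V,E)$ with total *mass* $b=\mu(V)\ge1$. A **split within $W$** is a pair $(X,M)$ of disjoint vertex sets such that:

- $N(M)\subseteq X$ and $|X|\le b/20$;
- $M$ is solved within $W$;
- every component of $G-X-M$ has weight at most $0.9b$.

**Lemma 3 (balanced cuts).** Let $H$ be an induced subgraph of $G$. Suppose that deleting some set $S$ with $|S|<b/(10\alpha)$ from $H$ leaves components of weight at most $0.8b$. Then we can find $X$ with $|X|\le b/40$ such that all components of $H-X$ have weight at most $0.9b$.

*Proof.* Maintain a current graph, initially $H$. While its weight exceeds $0.9b$, it has a separation of balance at least $0.1b$ with separator contained in $S$. Indeed, take for one side a single component of weight at least $0.1b$ if there is one. Otherwise add components until that side and the separator together reach weight $0.1b$.

The oracle therefore returns a separation $(P,S',Q)$, say with $\mu(P)\le\mu(Q)$. Add $S'$ to $X$ and continue with $Q$. The discarded side $P$ has weight at most $b/2$. The sets $P\cup S'$ are disjoint and each has weight more than $40|S'|$, so $|X|\le b/40$. ∎

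**Lemma 4 (enclosure).** Suppose we are given sets $Z,F$ and a number $q>0$, with $V\setminus(Z\cup F)$ solved within $W\ge0$. Suppose some $M_0\subseteq V\setminus F$ satisfies
$$\mu(M_0)\ge b/5,\qquad |N(M_0)|\le b/400,\qquad |Z\cap M_0|\le q.$$
Then we can find a split within $W+20q$.

*Proof.* Maximize $\mu(M)-20|N(M)|-\frac{b}{20q}|Z\cap M|$ over $M\subseteq V\setminus F$. The value at $M_0$ is at least $b/10$. So a maximizer has $\mu(M)\ge b/10$, $|N(M)|\le b/20$ and $|Z\cap M|\le20q$. Return $(N(M),M)$. ∎

**Lemma 5 (series).** Let $L_0,\dots,L_r$ be disjoint vertex sets of a graph $H$, each of size at most $q$. Let $Z$ be their union and $A_j=L_0\cup\dots\cup L_j$. Suppose $H-Z$ is solved within $W\ge0$, and for each $j$ some set of at most $k$ vertices meets all paths from $A_j$ to $Z\setminus A_j$. Then we can solve $H$ within $W+q+2k$.

*Proof.* Minimize $f_j(P)=|N[P]\cup A_j|-|P|$ over sets $P$ with $P\cap Z\subseteq A_j$. The minimum is at most $k$: delete the assumed separator and take the components meeting $A_j$. We have
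$$f_j(P\cap P')+f_{j+1}(P\cup P')\le f_j(P)+f_{j+1}(P').$$
So the union of minimizers for $j$ and $j+1$ is a minimizer for $j+1$. We thus obtain nested minimizers $P_0\subseteq\dots\subseteq P_r=V(H)$.

Put $Q_j=N[P_j]\cup A_j$ and $S_j=Q_j\setminus P_j$, with all sets of index $-1$ empty. The bags $Q_j\setminus P_{j-1}$ form a path decomposition. Indeed, each vertex occurs in an interval of bags, and an edge lies in bag $j$ for the first $j$ such that $P_j$ contains one of its ends.

Bag $j$ is the union of $S_{j-1}\cup S_j$ and $P_j\setminus Q_{j-1}$. The latter set occurs in no other bag and meets $Z$ only in $L_j$, so it is solved within $W+q$. Substitute its decomposition for bag $j$, adding $S_{j-1}\cup S_j$ throughout. ∎

## 3. The recursive statement

An **$(h,w)$-witness** for $(G,\mu)$ is a set $U^*$ with
$$\omega(U^*)\le h,\qquad |N(U^*)|\le w,\qquad \mu(U^*)\ge b/2.$$
The parameters $h,w$ are real numbers. Witnesses appear only in the analysis. Fix
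$$\lambda_1=10^{15},\qquad \lambda_2=10^6,\qquad \beta=10^{32}\alpha.$$

**Proposition 6.** There are two polynomial-time procedures, Narrow and Robust. On input $(G,\mu,W)$, each returns a split within $W$ or fails. For every $h$:

- Narrow succeeds if there is an $(h,b/(\lambda_1\alpha))$-witness and $W\ge\beta h-500b$.
- Robust succeeds if there is an $(h,b/(\lambda_2\alpha))$-witness and $W\ge\beta h+30\lambda_1b$.

Thus Narrow saves width, while Robust tolerates a witness with a larger boundary.

*Proof of Theorem 2.* We may assume $G$ is connected. Give one vertex $v$ weight $1$ and all others weight $0$. Any split has $X=\emptyset$ and $v\in M$, so $M=V$. Run Narrow with $W=\beta h$ for $h=1,2,\dots$. It succeeds by the time $h=\mathrm{pw}(G)+1$, because $V$ is then an $(h,0)$-witness. ∎

The two procedures call each other through a common routine, described next. Lemma 8 bounds the recursion tree on every input. The two guarantees are then proved together by induction on that tree.

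## 4. Carving out the tall regions

The *carving* routine receives $(G,\mu)$, a scale $a\in\{2b,\lambda_1b\}$, a budget $W'\ge0$, and a designated procedure, either Narrow or Robust.

During carving, some vertices are marked as deleted. For a set $D$ of undeleted vertices, $\partial D$ denotes the undeleted part of $N(D)$.

### Dissolving a set

To *dissolve* a set $D_0$ with base weights $\rho$, maintain a list of disjoint, pairwise nonadjacent *parts*, initially just $D_0$. Repeatedly take a part $D$ off the list. Let $H=G[D\cup\partial D]$, and let $\nu$ equal $1$ on $\partial D$ and $\rho$ on $D$. Call $m(D)=|\partial D|+\rho(D)$ the mass of $D$. Apply the first rule that works.

1. If $m(D)$ is at most a threshold specified below, declare $D$ *small*.
2. If $|D|\le m(D)$, do nothing further with $D$.
3. If the oracle returns a separation $(P,S,Q)$ of $(H,\nu)$, list the components of $G[D\setminus S]$.
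4. Make a recursive call on $(H,\nu,W')$. If it returns $(X,M)$, list the components of $G[D\setminus(X\cup M)]$.
5. Otherwise declare $D$ *hard* and delete $D\cup\partial D$.

In rule 3, a new part lying in $P$ has mass at most $\nu(P)+|S|<m(D)-|S|$, and likewise for $Q$. In rule 4, a new part has mass at most
$$0.9\,m(D)+|X|\le\min\{0.95\,m(D),\ m(D)-|X|\}.$$
Deletions only decrease masses. New parts are proper subsets of old ones, so there are $O(|D_0|)$ parts in total. Each separator is paid for by the drop in mass, so induction over the parts gives the following, at any later time:

> **(D)** If the undeleted portion of every small part is solved within $W''\ge W'$, then the undeleted portion of $D_0$ is solved within $W''+m(D_0)$.

### The two phases

Let $n=|V|$.

**Phase 1** builds a tree of *nodes* from the top down, starting with the root $V$. Every node $D$ will satisfy $|\partial D|\le a$. If $|D|\le2a$, it is a leaf. Otherwise dissolve $D$ with threshold $a$, calling Narrow in rule 4, and with
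$$\rho(v)=\max\{\mu(v),\,2a/|D|\}$$
rounded up to a multiple of $1/n_0$. The initial mass is at most $a+b+2a+1\le4a$. The small parts become the children of $D$. Each has boundary of size at most $a$ and has at most $|D|/2$ vertices.

For every hard part of this phase, put its vertices into a set $F$ and its boundary into a set $J$.

**Phase 2** visits the nodes of depth at least two, children before parents. It dissolves the undeleted portion of each node with $\rho=0$, calling the designated procedure in rule 4. The initial mass is at most $a$. The threshold for a part $D$ is $10^{-7}b|D|/n$.

When a part $D$ is declared small, put $\partial D$ into $J$ and delete $D\cup\partial D$. When a part $D$ is declared hard, record a **region** $H_i=D\cup\partial D$ with **core** $Z_i=\partial D$.

Finally put $Z=J\cup\bigcup_iZ_i$. After carving, all notation refers again to the whole graph $G$.

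**Lemma 7.** Assume the guarantees of Proposition 6 hold for the recursive calls.

**(a)** The sets $F,J,H_1,H_2,\dots$ are disjoint, $N(F)\subseteq J$, and $N(H_i\setminus Z_i)\subseteq Z$. The set $V\setminus(Z\cup F)$ is solved within $W'+9a$.

**(b)** We have $1\le|Z_i|\le a$, and the indicator of $Z_i$ is $\alpha$-linked in $G[H_i]$.

**(c)** Let $\lambda\in\{\lambda_1,\lambda_2\}$ be the witness constant of the designated procedure. Suppose $W'$ meets its budget requirement for $h=\ell$ and every mass in $[1,a]$. Then every $U\subseteq H_i$ with $\omega(U)\le\ell$ satisfies
$$|Z_i\cap U|\le\lambda\alpha\,|N(U)\cap H_i|.$$

**(d)** Suppose $\omega(U^*)\le h$, $|N(U^*)|\le w\le a/(\lambda_1\alpha)$ and $W'\ge\beta h-500a$. Then
$$|J\cap N[U^*]|+\mu(F\cap U^*)\le\alpha w+10^{-7}b.$$

*Proof.* (a) A part is always deleted together with all its undeleted neighbors. This gives disjointness and both neighborhood statements.

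By (D), the undeleted portion of a node is solved within $W'+a$ just after its Phase 2 visit. Applying (D) to its Phase 1 dissolution shows that it was solved within $W'+5a$ just before that visit. For leaves this is immediate. So every part deleted in Phase 2 is solved within $W'+5a$.

Two more applications of (D), at depths one and zero, solve the set of vertices never deleted within $W'+9a$. This set and the parts deleted in Phase 2 are pairwise nonadjacent, and they cover $V\setminus(Z\cup F)$.

(b) Masses in Phase 2 are integers at most $a$, and rules 1 and 3 did not apply to a hard part.

(c) Put $x=|N(U)\cap H_i|$. We may assume $\lambda\alpha x\le|Z_i|$. The call on $H_i$ failed, so $U$ was not a witness for it. Hence $|Z_i\setminus U|>|Z_i|/2\ge\alpha x$. By (b), $|Z_i\cap U|\le\alpha x$.

(d) Consider a hard part $D$ of Phase 1, with $H=D\cup\partial D$, weights $\nu$ and mass $m>a$. Narrow failed on it, so $\nu(U^*\cap H)<m/2$. Thus $\nu(H\setminus U^*)>m/2>\alpha w$. Since $\nu$ is $\alpha$-linked,
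$$\nu(N[U^*]\cap H)\le\alpha|N(U^*)\cap H|.$$
Sum over these disjoint sets $H$, using $\nu=1$ on $\partial D$ and $\nu\ge\mu$ on $D$. The small parts of Phase 2 are disjoint, so they add at most $10^{-7}b$ vertices to $J$. ∎

### Running time

Each procedure will carve at most once and otherwise do only polynomial nonrecursive work.

**Lemma 8.** The recursion tree has $n_0^{O(1)}$ calls on every input.

*Proof.* Give a call with $n$ vertices and mass $b$ the potential $\Phi=n^c(n_0/b)^{10}\ge1$, where $c\ge2$ is an absolute constant chosen below. It suffices to show that its direct subcalls have total potential at most $\Phi/2$. By rule 2, a subcall on a part $D$ has at most $\min\{n,2|D|\}$ vertices.

In Phase 1, every subcall has mass in $(a,4a]$, and $a\ge2b$. Each successful call reduces mass by a factor $0.95$, so a vertex lies in at most 30 called parts per node. Parts at depth $j$ have size at most $2^{-j}n$. The total potential divided by $\Phi$ is therefore at most
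$$2^{-10}\sum_D(2|D|/n)^2\le2^{-10}\cdot120\sum_{j\ge0}2^{-j}<1/4.$$

In Phase 2, consider the called parts with $2^{-j-1}<|D|/n\le2^{-j}$. Here $j\ge2$. They lie in nodes of depth at most $j$, and their masses are between $10^{-7}2^{-j-1}b$ and $\lambda_1b$. So each vertex lies in $O(j^2)$ of them, and there are $O(j^22^j)$ in all. Summing over $j$, the total potential divided by $\Phi$ is at most
$$\sum_{j\ge2}O(j^22^j)\,2^{(1-j)c}\,(10^7\,2^{j+1})^{10}.$$
This is below $1/4$ for a sufficiently large absolute constant $c$. ∎

## 5. The procedure Robust

Put $a=\lambda_1b$ and $W'=W-30a$, and fail if $W'<0$. Carve with Narrow designated. Run the algorithm of Lemma 4 with $q=a$. Return the result if it is a split within $W$, and fail otherwise.

To prove the guarantee, let $U^*$ be an $(h,w)$-witness with $w=b/(\lambda_2\alpha)$, and suppose $W\ge\beta h+30a$. Then $W'\ge\beta h$. Lemma 7(d) gives
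$$|J\cap N[U^*]|+\mu(F\cap U^*)\le2\cdot10^{-6}b.$$
Lemma 7(c), applied to each $U^*\cap H_i$, gives
$$|Z\cap U^*|\le\lambda_1\alpha w+2\cdot10^{-6}b\le a.$$
The set $M_0=U^*\setminus(F\cup J)$ has weight at least $b/5$. Its neighborhood lies in $N(U^*)\cup(J\cap U^*)$, so it has size at most $b/400$. Lemma 4 returns a split within $W'+9a+20a\le W$, as required.

## 6. The procedure Narrow

Put
$$a=2b,\quad W'=W-500b,\quad \Lambda=\lambda_2\alpha,\quad \varepsilon=10^{-6}b,\quad \theta=10\varepsilon.$$

### 6.1 The algorithm

The procedure generates candidates in the steps below. It returns any candidate that is a split within $W$, and fails if there is none.

**Step 1.** Run the algorithm of Lemma 3 on $G$. If it produces $X$, take the candidate $(X,\emptyset)$.

**Step 2.** If $W'<0$, stop. Otherwise carve with Robust designated.

**Step 3 (saturation).** A *link* is a path with distinct ends in $Z$ and no internal vertex in $Z$. By Lemma 7(a), if its interior meets $H_i$, then its whole interior lies in $H_i\setminus Z_i$. For $K\subseteq H_i$, define
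$$d_i(K)=\frac{|Z_i\setminus K|+\Lambda|N(K)\cap H_i|}{|Z_i|}.$$
For a union of cores $A$, obtain $A^+$ by adding every other core $Z_i$ that satisfies at least one of these rules:

- **(R1)** $2d_i(K)+|N(K)\cap A|/\theta\ge1$ for every $K\subseteq H_i$.
- **(R2)** There are more than $3\theta$ vertex-disjoint links from $A$ to $Z_i$.

For each region $k$, start with $A_0=Z_k$ and iterate $A_{j+1}=A_j^+$ until reaching a fixed point $A_\infty$. Compute a minimum vertex set $C(k)$ meeting all paths from $A_\infty$ to $Z\setminus A_\infty$. Let $M(k)$ be the union of the components of $G-C(k)$ that meet $A_\infty$.

Then $M(k)\cap Z\subseteq A_\infty$. In particular $M(k)$ avoids $J$, and hence avoids $F$. Solve $M(k)$ by the algorithm of Lemma 5, with layers $(A_j\setminus A_{j-1})\cap M(k)$, where $A_{-1}=\emptyset$.

**Step 4.** For every set of at most four regions, let $\widehat M$ and $\widehat C$ be the unions of their sets $M(k)$ and $C(k)$. Put $Z'=(Z\setminus\widehat M)\cup\widehat C$. Every component of $G-Z'-F$ lies in some $M(k)$ or avoids $Z$, so it is already solved. Obtain a candidate from Lemma 4 with $Z'$, $F$ and $q=9a$.

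**Step 5.** For every region $i$, minimize
$$g_i(K,P)=2d_i(K)+\frac{40}{b}\bigl|(N[P]\cup K)\setminus P\bigr|+\frac2b\,\mu(P)$$
over $K\subseteq H_i$ and $P\subseteq V$. Put $X=(N[P]\cup K)\setminus P$ for a minimizer. Run the algorithm of Lemma 3 on $G-P-X$. If it produces $X'$, take the candidate $(X\cup X',\emptyset)$.

### 6.2 Peaks and windows

Let $U^*$ be an $(h,w)$-witness with $w=b/(\lambda_1\alpha)$, and suppose $W\ge\beta h-500b$. Put $X^*=N(U^*)$. Fix a path decomposition $B_1,\dots,B_T$ of $G[U^*]$ with bags of size at most $h$. Set $B_t=\emptyset$ for all other integers $t$.

Choose a median time $t^*\in[1,T]$: the vertices occurring only before $t^*$ have weight at most $b/2$, and so do those occurring only after it. The set $V\setminus U^*$ also has weight at most $b/2$. So if $h+w<b/(10\alpha)$, the separator $B_{t^*}\cup X^*$ makes Step 1 succeed.

Assume from now on that $h+w\ge b/(10\alpha)$, so that $h>2w$. Since $\beta w=10^{17}b$,
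$$W'\ge\beta h-500a\ge\beta(h-w)+30\lambda_1a\ge0.$$
Lemma 7 therefore gives
$$|J\cap N[U^*]|+\mu(F\cap U^*)\le2\cdot10^{-7}b,\tag{1}$$
$$U\subseteq H_i,\ \ \omega(U)\le h-w\quad\Longrightarrow\quad|Z_i\cap U|\le\Lambda|N(U)\cap H_i|.\tag{2}$$

A time $t$ is a **peak** of region $i$ if $|B_t\cap H_i|>h-w$. Since $h>2w$, this holds for at most one region. We also regard each $t\notin[1,T]$ as a peak of its own empty dummy region.

A **window** is an interval $I=[p,q]$ whose ends $p<q$ are peaks. Their regions are its *end regions*. Define
$$V(I)=\bigcup_{t\in I}B_t,\qquad S(I)=B_p\cup B_q\cup X^*,$$
$$\mathrm{In}(I)=V(I)\setminus S(I),\qquad \mathrm{Out}(I)=V\setminus(V(I)\cup X^*).$$
Then $(\mathrm{In}(I),S(I),\mathrm{Out}(I))$ is a separation of $G$. Let $Y(I)$ consist of $X^*$, the vertices of $B_p$ outside the region of $p$, and the vertices of $B_q$ outside the region of $q$. Then $|Y(I)|\le3w$.

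For a non-dummy region $i$ that is not an end region, put $x_i=|S(I)\cap H_i|$. These vertices lie in $Y(I)$, so $\sum_ix_i\le3w$. Call $i$ *exceptional* for $I$ if $|Z_i|\le32\Lambda x_i$. Otherwise, by Lemma 7(b), all but at most $\alpha x_i<|Z_i|/32$ vertices of $Z_i$ lie in $\mathrm{In}(I)$, or all but that many lie in $\mathrm{Out}(I)$. Call $i$ *inner* or *outer* accordingly. Then
$$d_i(H_i\cap\mathrm{In}(I))<\tfrac1{16}\ \text{ if $i$ is inner},\qquad d_i(H_i\cap\mathrm{Out}(I))<\tfrac1{16}\ \text{ if $i$ is outer}.\tag{3}$$

The *error set* $E(I)$ consists of:

- $J\cap N[U^*]$;
- all exceptional cores;
- $Z_i\setminus\mathrm{In}(I)$ for inner $i$, and $Z_i\setminus\mathrm{Out}(I)$ for outer $i$.

By (1), $|E(I)|\le2\cdot10^{-7}b+96\Lambda w\le\varepsilon$.

**Lemma 9.** If $i$ is inner for $I=[p,q]$ and $d_i(K)\le1/2$, then $|B_t\cap K|>h-w$ for some $t$ with $p<t<q$.

*Proof.* Put $U=K\cap\mathrm{In}(I)$. Since $N(U)\subseteq N(K)\cup S(I)$,
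$$|Z_i\cap U|-\Lambda|N(U)\cap H_i|\ge|Z_i|\left(1-d_i(K)-\tfrac1{16}\right)>0.$$
By (2), $\omega(U)>h-w$. The vertices of $U$ occur only in bags strictly between $p$ and $q$, so one of those bags contains more than $h-w$ of them. ∎

Taking $K=H_i$ shows that every inner region has a peak in $I$. Consequently,
$$Z\cap V(I)\subseteq E(I)\cup\bigcup\{Z_i:\ i\text{ has a peak in }I\}.\tag{4}$$

**Padding.** Given a window $I_0=[p_0,q_0]$, choose $q_1,p_1,q_2,p_2$ in this order. Each is the nearest peak beyond the previous end on its side whose region differs from those of all ends chosen so far, including $p_0,q_0$. The dummy peaks ensure that it exists. Put $I_r=[p_r,q_r]$. Applying (4) on each side gives:

> **(P)** For $r\in\{1,2\}$, all but at most $2\varepsilon$ vertices of $Z\cap\bigl(V([p_r,p_0])\cup V([q_0,q_r])\bigr)$ lie in the cores of the at most $2r+2$ end regions of $I_0,\dots,I_r$.

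Call region $k$ **live** if $|Z_k\cap U^*|>\varepsilon$.

**Lemma 10.** Let $k$ be live, and let $0=t_0<\dots<t_m=T+1$ be peaks of regions other than $k$. Then $k$ is inner for some $[t_{j-1},t_j]$.

*Proof.* Error sets have size at most $\varepsilon$. So $k$ is never exceptional, and it is inner for $[0,T+1]$. Take the least $j\ge1$ for which it is inner for $[0,t_j]$. If $j=1$ we are done. Otherwise $k$ is outer for $[0,t_{j-1}]$, so more than $15/16$ of its core lies in
$$\mathrm{In}([0,t_j])\cap\mathrm{Out}([0,t_{j-1}])\subseteq\mathrm{In}([t_{j-1},t_j]).\qquad∎$$

### 6.3 Saturation follows the optimal sweep

We use the following observation twice.

> **(O)** If $i$ is outer for $I$ and $|A\setminus\mathrm{In}(I)|\le3\varepsilon$, then $i$ does not satisfy (R1) for $A$.

Indeed, $K=H_i\cap\mathrm{Out}(I)$ has no neighbor in $\mathrm{In}(I)$. By (3), the expression in (R1) is less than $1/8+3/10$.

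Fix a live region $k$ and its sequence $A_0,A_1,\dots$ from Step 3. The next lemma says that each $A_j$ is nearly the part of $Z$ in one window.

**Lemma 11.** For each $A=A_j$ there is a window $I$ with
$$|A\setminus\mathrm{In}(I)|\le\varepsilon,\qquad |(Z\cap\mathrm{In}(I))\setminus A^+|\le2a+\varepsilon.$$
Moreover, some set of at most $9\theta$ vertices meets every link from $A$ to $Z\setminus A^+$.

*Proof.* For each core $Z_i$ outside $A^+$, fix a set $K_i$ violating (R1). Then
$$d_i(K_i)<\tfrac12,\qquad |N(K_i)\cap A|<\theta,\qquad |N(K_i)\cap H_i|\le\frac a{2\Lambda}\le\varepsilon.$$
Call $t$ a *barrier* if $|B_t\cap K_i|>h-w$ for one of these $i$. In that case put
$$R_t=(B_t\setminus K_i)\cup X^*\cup\bigl(N(K_i)\cap(H_i\cup A)\bigr).$$
Also call $0$ and $T+1$ barriers, with $R_t=X^*$. In all cases $|R_t|\le\theta+2\varepsilon$.

For a barrier $t$ of region $i$, every link from $A$ to $Z\setminus Z_i$ that meets $B_t\cup X^*$ also meets $R_t$. This is clear if the link avoids $K_i$. Otherwise it meets $K_i$ at an internal vertex, so its whole interior lies in $H_i$. The vertex just before its first vertex in $K_i$ then belongs to $N(K_i)\cap(H_i\cup A)$.

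By Lemma 10, there are consecutive barriers $p<q$ such that $k$ is inner for $I=[p,q]$. The cores of its end regions are disjoint from $A^+$. Put $R=E(I)\cup R_p\cup R_q$, so that $|R|\le3\theta$. We have shown:

> $(*)$ $R$ meets every link that starts in $A\cap(\mathrm{In}(I)\cup E(I))$ and ends at a vertex of $\mathrm{Out}(I)\cup E(I)$ outside the two end cores.

*Every inner core lies in $A^+$.* Otherwise Lemma 9, applied to $K_i$, would give a barrier strictly between $p$ and $q$.

*We have $A\subseteq\mathrm{In}(I)\cup E(I)$.* We prove this for $A_0,\dots,A_j$ in turn. It holds for $A_0$ because $k$ is inner. Suppose it holds for $A_r$ with $r<j$. No outer region satisfies (R1) for $A_r$, by (O). None satisfies (R2), by $(*)$. The end cores are not in $A$. So every core added to $A_r$ is inner or exceptional, as required.

These two facts give the two stated inequalities. They also show that $Z\setminus A^+$ lies in the union of $\mathrm{Out}(I)$, $E(I)$ and the two end cores. By $(*)$, the set $R$ meets all links from $A$ to $Z\setminus A^+$ that do not end in an end core. A nonempty end core fails (R2), so by Menger's theorem at most $3\theta$ further vertices meet all links from $A$ to it. The total is at most $9\theta$. ∎

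Next we show that one round of saturation cannot travel far.

**Lemma 12.** Let $A$ be a union of cores, and let $I_0$ be a window with $|A\setminus\mathrm{In}(I_0)|\le3\varepsilon$. Its padding $I_2$ satisfies
$$|A^+\setminus\mathrm{In}(I_2)|\le|A\setminus\mathrm{In}(I_0)|+2\varepsilon,\qquad |Z\cap(\mathrm{In}(I_2)\setminus\mathrm{In}(I_0))|\le7a.$$

*Proof.* The second inequality follows from (P). For the first, let $Z_i$ be a newly added core. Choose $r\in\{1,2\}$ such that $i$ is not an end region of $I_r$. We show that $i$ is not outer for $I_r$.

Suppose it is. By (O), it fails (R1). A link from $\mathrm{In}(I_0)$ to $\mathrm{Out}(I_r)$ meets both $S(I_0)$ and $S(I_r)$ at internal vertices. These windows share no end region, and the interior of a link meets at most one region. So the link meets $Y(I_0)\cup Y(I_r)$. Hence every link from $A$ to $Z_i$ meets
$$(A\setminus\mathrm{In}(I_0))\cup E(I_r)\cup Y(I_0)\cup Y(I_r).$$
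This set has at most $4\varepsilon+6w\le3\theta$ vertices. So (R2) fails too, a contradiction.

Thus all new cores lie in $\mathrm{In}(I_2)\cup E(I_1)\cup E(I_2)$. ∎

**Lemma 13.** If $k$ is live, then $|C(k)|\le9\theta$ and Step 3 solves $M(k)$ within $W'+62a$.

*Proof.* Every path from a set $A\subseteq Z$ to $Z\setminus A$ contains a link between these sets. So Lemma 11 at the fixed point gives $|C(k)|\le9\theta$.

We now bound the layers. Apply Lemma 10 to all peaks in $[0,T+1]$ of regions other than $k$. This gives a window $I$ for which $k$ is inner and in which at most three regions have peaks. By (4), $|Z\cap V(I)|\le3a+\varepsilon$. Lemma 12 gives
$$|A_1|\le(3a+\varepsilon)+7a+3\varepsilon\le11a.$$

For $j\ge0$, take the window $I$ of Lemma 11 for $A_j$ and apply Lemma 12 twice. We get a window $I'$ with $|A_{j+2}\setminus\mathrm{In}(I')|\le5\varepsilon$ and $|Z\cap(\mathrm{In}(I')\setminus\mathrm{In}(I))|\le14a$. Therefore
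$$|A_{j+2}\setminus A_{j+1}|\le5\varepsilon+14a+(2a+\varepsilon)\le17a.$$

So every layer has size at most $17a$. The layer $A_{j+1}\setminus A_j$, together with the set from Lemma 11, meets all paths from $A_j$ to $Z\setminus A_j$ and has at most $18a$ vertices. Lemma 5 gives the bound $(W'+9a)+17a+36a=W'+62a$. ∎

### 6.4 One of Steps 4 and 5 succeeds

**A window around the median.** Start with consecutive peaks $p\le t^*<q$. By (4), a window between consecutive peaks has at most $2a+\varepsilon$ vertices of $Z$ in its bags. Extend the window one peak at a time within $[0,T+1]$. Stop when its bags contain more than $2a+\varepsilon$ vertices of $Z$, or when it equals $[0,T+1]$. Call the result $I_0$.

Then $|Z\cap V(I_0)|\le4a+2\varepsilon$. If $I_0\ne[0,T+1]$, it has an inner region, because the end cores and the error set contain at most $2a+\varepsilon$ vertices.

**Enclosing the window.** Pad $I_0$ to $I_1$. By (P), $|Z\cap V(I_1)|\le8a+4\varepsilon$. Put
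$$S'=Y(I_0)\cup Y(I_1)\cup\Bigl(Z\cap\bigl(V([p_1,p_0])\cup V([q_0,q_1])\bigr)\Bigr).$$
Let $M_0$ be the union of the components of $G-S'$ that meet $V(I_0)$.

We claim that $M_0\subseteq V(I_1)$. A path in $G-S'$ starting in $V(I_0)$ avoids $X^*$, so it stays in $U^*$. Suppose it leaves $V(I_1)$, say on the right. Then it contains a subpath from $B_{q_0}$ to $B_{q_1}$ inside $V([q_0,q_1])$. This subpath avoids $Z$. Its ends avoid $Y(I_0)\cup Y(I_1)$, so they lie in two different regions. This contradicts Lemma 7(a).

Consider the iteration of Step 4 that uses the live end regions of $I_0$ and $I_1$. There are at most four, and their cores lie in $\widehat M\cup\widehat C$. By (P), the set $S'$ has at most $6w+2\varepsilon+4\varepsilon\le\theta$ vertices outside those cores. By Lemma 13, $|\widehat C|\le36\theta$. Hence $M_1=M_0\cup\widehat M$ satisfies
$$\bigl|(N[M_1]\cup V(I_0))\setminus M_1\bigr|\le37\theta.\tag{5}$$

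**Case 1: $\mu(M_1)\ge b/4$.** Put $M_2=M_1\setminus(F\cup J)$. Recall that $\widehat M$ avoids $F\cup J$, that $M_0\subseteq U^*$, and that $N(F)\subseteq J$. By (1) and (5),
$$\mu(M_2)\ge b/5,\qquad |N(M_2)|\le38\theta\le b/400.$$
Also $|Z'\cap M_2|\le|\widehat C|+|Z\cap V(I_1)|\le9a$. By Lemma 13, $V\setminus(Z'\cup F)$ is solved within $W'+62a$. So Step 4 finds a split within
$$W'+62a+180a=W'+484b\le W.$$

**Case 2: $\mu(M_1)<b/4$.** By (5), $\mu(V(I_0))<0.3b$. Since $\mu(U^*)\ge b/2$, we have $I_0\ne[0,T+1]$, so $I_0$ has an inner region $i$. By (3) and (5),
$$g_i\bigl(H_i\cap\mathrm{In}(I_0),\,M_1\bigr)<\frac18+\frac{40\cdot37\theta}{b}+\frac12<1.$$
The minimizer $(K,P)$ in Step 5 therefore satisfies
$$d_i(K)<1/2,\qquad |X|<b/40,\qquad \mu(P)<b/2.$$

By Lemma 9, some $t\in I_0$ has $|B_t\setminus K|<w$. Since $K\subseteq P\cup X$, the set $B_t\cup X^*$ has at most $2w<b/(10\alpha)$ vertices in $G-P-X$.

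After deleting those vertices, each component lies outside $U^*$, or occurs entirely before $t$, or occurs entirely after $t$. Both $t$ and the median $t^*$ lie in $I_0$, so each component has weight at most $b/2+\mu(V(I_0))<0.8b$. Thus Lemma 3 produces a set $X'$ with $|X'|\le b/40$. Since $N(P)\subseteq X$ and $\mu(P)<b/2$, the candidate $(X\cup X',\emptyset)$ is a split.

Narrow succeeds in both cases. This completes the induction, and proves Proposition 6 and Theorem 2. ∎

## 7. Proof of Theorem 1

**Pathwidth.** The *sparsity* of a separation is $|S|/(\nu(P\cup S)\,\nu(Q\cup S))$. Feige, Hajiaghayi and Lee [8] approximate minimum sparsity in polynomial time, for arbitrary nonnegative weights, within the following factors:

- $O(\sqrt{\log n})$ in general;
- more precisely, $O(\sqrt{\log(m+2)})$, where $m$ is the size of an optimal separator;
- $O(1)$ on graphs excluding a fixed minor.

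The denominator of the sparsity lies between $\nu(V)/2$ and $\nu(V)$ times the balance. So a $\rho$-approximation gives a $\lceil80\rho\rceil$-oracle. Our reduction makes polynomially many queries, so repetition makes the error probability of a randomized oracle negligible.

Every weighted graph has a separation with $|S|\le\mathrm{tw}+1$ and balance at least $\nu(V)/3$. A separation of minimum sparsity therefore has $|S|\le9(\mathrm{tw}+1)$. Thus $\alpha=O(\sqrt{\log(\mathrm{tw}+2)})$ works for all induced subgraphs. A suitable value of $\alpha$ can be computed from the treewidth approximation of [8]. Theorem 2 now gives the pathwidth claims in parts 1 and 2.

For part 3, compute a tree decomposition of width at most $2\,\mathrm{tw}+1$ in time $2^{O(\mathrm{tw})}n$ [13]. Run the standard dynamic program over partitions of each bag into $P,S,Q$, recording $|S|$, $\nu(P)$ and $\nu(Q)$. These take polynomially many values because weights are multiples of $1/n_0$. This is a 40-oracle running in time $2^{O(\mathrm{tw})}n_0^{O(1)}$.

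**Cutwidth.** We use the standard passage to the line graph $L(G)$. Given a vertex ordering of cutwidth $c$, assign to each vertex the edges crossing the gap just before or just after it. This is a path decomposition of $L(G)$ with bags of size at most $2c$.

Conversely, take a path decomposition of $L(G)$ with bags of size at most $W$. The edges at a vertex $v$ form a clique, so they lie in a common bag $t(v)$. Order the vertices by $t(v)$. Every edge crossing the gap after $v$ lies in bag $t(v)$, so this ordering has cutwidth at most $W$. Since $\mathrm{tw}(L(G))\le2\,\mathrm{cw}(G)\le n^2$, part 1 follows.

For part 2 we need an $O(1)$-oracle for $L(G')$, where $G'$ is any subgraph of $G$. Give each vertex of $G'$ a weight $\pi(v)$ equal to half the $\nu$-weight of its incident edges.

A separation $(P,S,Q)$ of $L(G')$ with balance $x$ yields a cut of $G'$, whose one side consists of the endpoints of the edges in $P$. This cut has at most $|S|$ edges, and both sides have $\pi$-weight at least $x-|S|$. Conversely, the edges of any cut of $G'$ form the separator of a separation of $L(G')$ whose balance is at least the $\pi$-weight of the lighter side.

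Klein, Plotkin and Rao [12] approximate uniform sparsest cut within a constant factor on capacitated graphs excluding a fixed clique minor. The weights $\pi$ can be simulated by polynomially many pendant vertices attached by edges of very large capacity. This provides the required oracle and completes the proof. ∎
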